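\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,times}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sD}{\mathsf{D}}
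\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\num}{\mathrm{num}}
\newcommand{\triv}{\mathrm{triv}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\jac}{jac}

\begin{document}
\title[Stable Pairs and Global Estimates]{Stable Pairs and Global Coercive Estimates with Nearly Optimal Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
By a theorem of Paul, a projective manifold is stable exactly when its Mabuchi energy is proper on the Bergman metrics of the embedding. We show that the coercive estimate given by the $k$-th embedding of a polarized manifold holds on \emph{all} K\"ahler metrics, once its slope is lowered by $C(\log k)^2/k$. The constant depends only on the dimension and the degree, and the power of $k$ is optimal. It is enough to know the estimate along one parameter subgroups.
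\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Statement of Results}
Let $X$ be a complex projective manifold of dimension $n$, and let $L$ be a very ample line bundle of degree $d=L^n$. Fix a K\"ahler form $\om\in c_1(L)$, the curvature of a metric $h$. We write $\mu$ for its average scalar curvature, $\cH_\om$ for its K\"ahler potentials, $\nu_\om$ for the Mabuchi energy and $J_\om$ for Aubin's functional. For $k\geq2$ let $X_k\subset\PP^{N_k}$ be the image of $X$ under $|kL|$, and let
\[
\cB_k:=\Big\{\tfrac1k\log\textstyle\sum_i|s_i|^2_{h^k}\ \Big|\ (s_i)\ \mbox{a basis of}\ H^0(X,kL)\Big\}\subset\cH_\om\ .
\]
The main theorem of \cite{paul13} states that $X_k$ is stable\footnote{Stability and its exponent are recalled in Section \ref{pairs}.} if and only if $\nu_\om$ is proper on $\cB_k$. We determine what it costs to replace $\cB_k$ by $\cH_\om$ in this statement.

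\begin{definition}
The \textbf{\emph{threshold}} $\gamma$ is the supremum of the $a\in\R$ for which $\nu_\om-aJ_\om$ is bounded below on $\cH_\om$. We define $\gamma_k$ by asking for a lower bound on $\cB_k$ only, and $\gamma_k^{\num}$ by asking for a lower bound along each algebraic one parameter subgroup of $SL(N_k+1,\C)$ separately.
\end{definition}

\begin{theorem}\label{main}
There is a constant $C=C(n,d)$ such that for every $k\geq2$
\begin{align}\label{rate}
\gamma\ \leq\ \gamma_k\ \leq\ \gamma_k^{\num}\ \leq\ \gamma+C\,\frac{(\log k)^2}{k}\ .
\end{align}
In particular, if $X_k$ is stable with exponent $m$, then $\nu_\om-aJ_\om$ is bounded below on \textbf{all} of $\cH_\om$ for every
\[
a<\frac{n(n+1)k-\mu}{m+1}-C\,\frac{(\log k)^2}{k}\ .
\]
\end{theorem}

Nothing is assumed about the sign of $\gamma$ or the automorphisms of $X$. The power of $k$ cannot be improved, even for a single manifold.

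\begin{theorem}\label{sharp}
Let $X$ be a curve of genus $g\geq2$ and $L$ a very general line bundle of degree $d\geq2g+1$. Then $\gamma=2g/d$, and $\gamma_k\geq\gamma+2/(d^2k)$ for every $k\geq 2$.
\end{theorem}

\begin{remark}
These theorems leave a gap of $(\log k)^2$. We do not know whether \eqref{rate} holds with $C/k$. The logarithm enters only through Lemma \ref{scales}.
\end{remark}

Let $m_k$ be the least stability exponent of $X_k$, with $m_k=\infty$ if $X_k$ is not stable. It grows either linearly or at least almost quadratically.

\begin{corollary}\label{dichotomy}
There is a constant $c=c(n,d)>0$ with the following property.
\begin{enumerate}
\item If $\nu_\om$ is proper on $\cH_\om$, then $m_k=n(n+1)k/\gamma+O((\log k)^2)$.
\item Otherwise $m_k\geq ck^2/(\log k)^2$ for every $k\geq2$.
\end{enumerate}
\end{corollary}
Thus one embedding which is stable with exponent less than $ck^2/(\log k)^2$ forces properness, and hence by \cite{cc} the existence of a constant scalar curvature metric in $c_1(L)$.

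\begin{remark}
In \cite{paul13} and \cite{paul21} the passage from the $\cB_k$ to $\cH_\om$ requires all large $k$, together with a uniform bound on the additive constants. Dervan and Reboulet \cite{dr} characterize properness on $\cB_k$ by means of arcs. The closest earlier result is Trusiani's solution \cite{tru} of the uniform Yau--Tian--Donaldson conjecture. Combined with \cite{li} and \cite{bj3} it identifies $\gamma$ with $\inf_k\gamma_k^{\num}$, without a rate. We use this identification as our starting point (Theorem \ref{known}). Rates for the valuative $\alpha$ and $\delta$ invariants, which are different quantities, are studied in \cite{jrt} and \cite{peng}.
\end{remark}

\begin{remark}
The numerical criterion for general pairs asserted in \cite{paul13} was disproved in \cite{psz}, and we do not use it. Theorem \ref{main} shows that for the Mabuchi energy it holds up to the error $C(\log k)^2/k$.
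\end{remark}

To close this section we outline the proof and its sources. We take a test configuration $\vp$, of uncontrolled exponent, which nearly computes $\gamma$. We approximate it by one of exponent $k$ without increasing the entropy by much. The increase is about $k$ times the error in energy. Multiplier ideals give an error in energy of order $k^{-1}$, and we need order $k^{-2}$. Near minimality gives such a second order bound for the envelopes of $\vp+A/l$, where $A$ is the log discrepancy. These envelopes were used by Darvas and Zhang \cite{dz}. The main new step, Proposition \ref{peak}, produces sections with nondegenerate Jacobian at every contact point of such an envelope. It rests on the positivity theorem of Berndtsson and P\u{a}un \cite{bp}, applied along a flag of linear projections, and on a global form of Musta\c{t}\u{a}'s summation formula \cite{mus}, \cite{jm}. The idea of bounding discrepancies by Jacobians appears in \cite{tru} and in Boucksom's appendix to it.

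Throughout, $x\lesssim y$ means $x\leq Cy$ with $C=C(n,d)$. The non-Archimedean notation is fixed in Section \ref{app1}, and the analytic theorems we quote are stated in Section \ref{app2}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stable Pairs and Thresholds}\label{pairs}
Let $v\in\mathbb V$ and $w\in\mathbb W$ be nonzero vectors in representations of $SL(N_k+1,\C)$. Following \cite{paul13}, $(v,w)$ is \emph{semistable} if the orbits of $[(v,w)]$ and $[(v,0)]$ have disjoint closures. Equivalently \cite[\S4.2]{paul13}, $\log\|\sigma w\|^2-\log\|\sigma v\|^2$ is bounded below on the group. The pair is \emph{stable with exponent} $m\geq 1$ if $(\mathbb I^{q}\otimes v^m,w^{m+1})$ is semistable. Here $\mathbb I$ is the identity matrix, and $q$ is the least positive integer such that $q$ times the weight polytope of $\mathbb I$ contains the weights of $\mathbb V$.

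Stability of $X_k$ refers to $v=R^{\deg\Delta}$ and $w=\Delta^{\deg R}$, where $R$ is the Chow form of $X_k$ and $\Delta$ is the equation of the dual variety of $X_k\times\PP^{n-1}$. With $d_k=k^nd$ one has
\[
\deg R=(n+1)d_k\ ,\quad \deg\Delta=d_k\big(n(n+1)-\mu/k\big)\ ,\quad q=\deg R\cdot\deg\Delta\ .
\]
Put $c_k:=n(n+1)k-\mu$. Since $K_X+(n+1)L$ is nef, $\mu\leq n(n+1)$ and $c_k\geq k$. The next proposition is Paul's theorem with the constant made explicit.

\begin{proposition}\label{exponent}
$X_k$ is stable with exponent $m$ if and only if $\nu_\om-\frac{c_k}{m+1}J_\om$ is bounded below on $\cB_k$.
\end{proposition}
\begin{proof}
Let $\vp_\sigma\in\cB_k$ correspond to $\sigma$. Theorem A of \cite{paul12} and the formula for the Chow norm recalled in \cite[\S4.3]{paul13} give, up to bounded functions of $\sigma$,
\begin{align*}
\log\|\sigma w\|^2-\log\|\sigma v\|^2&=(n+1)d_k^2\,\nu_\om(\vp_\sigma)\ ,\\
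\frac{qk}{d}\int_X\vp_\sigma\om^n-\log\|\sigma v\|^2&=(n+1)d_k^2\,c_k\,J_\om(\vp_\sigma)\ .
\end{align*}
The mean of $k\vp_\sigma$ differs from its supremum by a bounded amount. The supremum is $\log\|\sigma\|^2+O(1)$, because $X_k$ spans $\PP^{N_k}$. Now subtract the second line from $m+1$ times the first.
\end{proof}

\begin{theorem}[\cite{li}, \cite{bj3}, \cite{tru}]\label{known}
Every continuous psh function $\chi$ on $X^{\mathrm{an}}$ satisfies $\sM(\chi)\geq\gamma\sJ(\chi)$, and $\gamma$ is the infimum of $\sM/\sJ$ over ample test configurations with $\sJ>0$.
\end{theorem}
We indicate how to extract this statement from the references. By \cite[Theorem C]{bj3}, the slope of $\nu_\om$ along a finite energy geodesic ray is $\sM(\chi)$ if the ray comes from a non-Archimedean potential $\chi$, and is $+\infty$ otherwise. In the first case the slope of $J_\om$ is $\sJ(\chi)$. This gives the inequality. If $a>\gamma$, convexity of $\nu_\om$ and compactness under an entropy bound give a ray on which $J_\om$ has slope $1$ and $\nu_\om$ has slope at most $a$. By \cite[Corollary A]{tru} the corresponding $\chi$ is approximated by ample test configurations, with convergence of $\sM$ and $\sJ$.

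We fix
\[
b:=d+2n+2\ .
\]
The bundle $K_X+(n+1)L$ is generated by Jacobians of sections of $L$. The bundle $dL-K_X$ is globally generated, because the double point divisors of projections to $\PP^{n+1}$ generate $(d-n-2)L-K_X$ (see \cite{bm}). In particular $bL\pm K_X$ are nef, and monotonicity of the energy pairing gives
\begin{align}\label{ricci}
|\sR+\mu\sE|\lesssim\sJ\ .
\end{align}

Let $(s_\alpha)$ be a basis of $H^0(X,kL)$ and $\lambda_\alpha\in\Q$. After scaling and translating the $\lambda_\alpha$, the function $\psi=\frac1k\max_\alpha(\log|s_\alpha|+\lambda_\alpha)$ comes from a one parameter subgroup. The slopes of $\nu_\om$ and $J_\om$ along it are $\sM(\psi)$ and $\sJ(\psi)$ by \cite[\S3]{bhj}. Hence
\begin{align}\label{slope}
\gamma_k^{\num}\leq\sM(\psi)/\sJ(\psi)\qquad\mbox{if}\ \sJ(\psi)>0\ .
\end{align}
For example, let $s\in H^0(X,L)$ have smooth divisor. Then $\psi=\max(\log|s|,-1)$ has this form for every $k$, with $\sH(\psi)=1$ and $\sJ(\psi)=n/(n+1)$. Together with \eqref{ricci} and $\sH\geq0$ this shows that
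\begin{align}\label{bounded}
|\gamma|+|\gamma_k^{\num}|\lesssim1\ .
\end{align}
So in proving \eqref{rate} we may assume that $k$ is large in terms of $n$ and $d$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Almost Minimizing Degenerations}\label{minimizing}
Fix $k$. By Theorem \ref{known} there is an ample test configuration $\tau:(\cX,\cL)\to\C$ whose potential $\vp$ satisfies
\begin{align}\label{almost}
\sup\vp=0\ ,\qquad T:=\sJ(\vp)>0\ ,\qquad\sM(\vp)<(\gamma+1/k)\,T\ .
\end{align}
We may assume that $\cX$ is smooth, dominates $X\times\C$, and has reduced simple normal crossing central fiber $\cX_0=\sum_{w\in\Sigma}E_w$. Indeed, $\sM/\sJ$ is invariant under base change, so we can apply equivariant semistable reduction (see \cite{lx}) and then perturb $\cL$ to make it relatively ample again.

We regard $\Sigma$ as a finite set of valuations on $X$. It contains the trivial valuation $v_\triv$, and
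\[
\cL=L+\sum_w\vp(w)E_w\ ,\qquad K_{\cX/\C}=K_X+\sum_wA(w)E_w\ .
\]
Put $u:=-\vp\geq0$ and $\fm:=\MA(\vp)$, a probability measure on $\Sigma$. By \eqref{ricci}, \eqref{bounded} and \eqref{almost},
\begin{align}\label{size}
\int A\,d\fm\lesssim T\ ,\qquad\int u\,d\fm=\sI(\vp,0)\lesssim T\ .
\end{align}

\begin{definition}
A function $r$ on $X^{\mathrm{an}}$ has \textbf{\emph{level}} $a\geq0$ if $a\vp+r$ is $aL$-psh. For $F\in\R^\Sigma$ and $a>0$, let $\Pi_a(F)$ be the largest function of level $a$ which is at most $F$ on $\Sigma$.
\end{definition}
Levels add under sums, and a function of level $a$ has every larger level. Constants have level $0$ and $u$ has level $1$. The envelope $\Pi_a(F)$ is continuous, and $\Pi_a(0)=0$. For $l\geq1$ we set
\[
\vp_l:=\vp+\tfrac1l\Pi_l(A)\ ,\quad\fm_l:=\MA(\vp_l)\ ,\quad S_l:=\{v\in\Sigma\ |\ \Pi_l(A)(v)=A(v)\}\ .
\]
By orthogonality $\fm_l$ is supported on the \emph{contact set} $S_l$. Since $A\geq0$ and $A(v_\triv)=0$, we have $\vp\leq\vp_l\leq0$.

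Write $\sM-\gamma\sJ=\sH+\sF$, so that $\sF=\sR+\mu\sE-\gamma\sJ$.

\begin{lemma}\label{lipschitz}
If $\chi$ is continuous and psh with $\vp\leq\chi\leq0$, then
\[
|\sF(\chi)-\sF(\vp)|\lesssim\int(\chi-\vp)\,d\fm+\sqrt{T\,\sI(\vp,\chi)}\ .
\]
\end{lemma}
\begin{proof}
Put $g=\chi-\vp$. We have $\sJ=-\sE$ at both functions, and $0\leq\sE(\chi)-\sE(\vp)\leq\int g\,d\fm$. It remains to treat $\sR$. The difference $d\,(\sR(\chi)-\sR(\vp))$ is the sum of the $n$ terms $(0,g)\cdot(K_X,0)\cdot\Gamma$ with $\Gamma=(L,\vp)^j\cdot(L,\chi)^{n-1-j}$. As $g\geq0$ and $bL\pm K_X$ are nef, each has absolute value at most $b$ times
\[
(0,g)\cdot(L,0)\cdot\Gamma=(0,g)\cdot(L,\vp)\cdot\Gamma-(0,g)\cdot(0,\vp)\cdot\Gamma\ .
\]
The first term on the right increases when a factor $(L,\chi)$ is replaced by $(L,\vp)$, so it is at most $d\int g\,d\fm$. To the second we apply the Cauchy--Schwarz inequality. Here $-(0,g)^2\cdot\Gamma\leq d\,\sI(\vp,\chi)$, and monotonicity gives
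\[
-(0,\vp)^2\cdot\Gamma\leq-(L,\vp)^2\cdot\Gamma\leq-(L,\vp)^{n+1}=(n+1)dT\ .\qedhere
\]
\end{proof}

\begin{lemma}\label{flow}
$\sI(\vp,\vp_l)\lesssim T/l^2$ for $1\leq l\leq(n+1)k$.
\end{lemma}
\begin{proof}
We have $l(\vp_l-\vp)\leq A$ on $\Sigma$, with equality on the support of $\fm_l$. Hence
\[
l\,\sI(\vp,\vp_l)\leq\sH(\vp)-\sH(\vp_l)\leq T/k+\sF(\vp_l)-\sF(\vp)\ ,
\]
by \eqref{almost} and Theorem \ref{known} applied to $\vp_l$. By Lemma \ref{lipschitz} and \eqref{size} the right side is $\lesssim T/l+\sqrt{T\,\sI(\vp,\vp_l)}$. The claim follows.
\end{proof}

The next lemma transfers this second order bound to any obstacle that can be touched along the same contact sets. In it $l$ runs through the powers of $2$, and $C_0$ is a power of $2$ depending only on $n$ and $d$.

\begin{lemma}\label{scales}
Let $F\in\R^\Sigma$ satisfy $\int F\,d\fm\lesssim T$. Let $0=r_1\leq r_2\leq r_4\leq\cdots$ be continuous functions, with $r_l$ of level $l$. Assume that $r_l\leq F$ on $\Sigma$, with equality on $S_{l/C_0}$ when $l\geq C_0$. Then
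\[
\sI(\vp,\vp+r_l/l)\lesssim T(\log k)^2/l^2\qquad\mbox{for}\ l\leq k\ .
\]
\end{lemma}
\begin{proof}
Put $a_l:=l\int(r_{2l}-r_l)\,d\fm\geq0$ and $V_l:=T+\sum_{l'<l}a_{l'}$. For $0\leq s\leq1/(2l)$ the function $\vp+sr_{2l}$ is a convex combination of psh functions in which $\vp$ has weight $1-2ls$. So its Monge--Amp\`ere measure is at least $(1-2ls)^n\fm$, and concavity of $\sE$ gives
\[
\sE(\vp+sr_{2l})-\sE(\vp+sr_l)\geq s(1-2nls)\int(r_{2l}-r_l)\,d\fm\ .
\]
This says that $\sD(\vp,\vp+sr_{2l})\leq\sD(\vp,\vp+sr_l)+2ns^2a_l$. Summing,
\begin{align}\label{summed}
\sD(\vp,\vp+sr_l)\leq2ns^2V_l\qquad\mbox{for}\ 0\leq s\leq1/l\ .
\end{align}
Clearly $V_{C_0}\lesssim T$. Let $C_0\leq l\leq k$, and put $\chi=\vp+r_l/(2l)$ and $\chi'=\vp+r_{2l}/(2l)$. These agree on the support of $\fm_{l/C_0}$. By \eqref{bilinear}, \eqref{summed} and Lemma \ref{flow},
\[
a_l=2l^2\int(\chi'-\chi)\,(d\fm-d\fm_{l/C_0})\lesssim tV_{2l}+T/t\qquad(0<t\leq1)\ .
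\]
Taking $t=\sqrt{T/V_{2l}}$ gives $V_{2l}-V_l\lesssim\sqrt{TV_{2l}}$, hence $\sqrt{V_{2l}}-\sqrt{V_l}\lesssim\sqrt T$. Therefore $V_l\lesssim T(\log k)^2$ for $l\leq k$, and \eqref{summed} finishes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sections and their Jacobians}\label{sections}
In the proofs of this section the symbols $C$ and $O(1)$ may depend on all the data. They leave no trace in the statements.

Choose general sections $z_0,\dots,z_n$ of $L$ and put $\zeta_j=z_j/z_0$. For $w\in\Sigma$ let $A_j(w)$ be the order along $E_w$ of the form $d\tau\wedge d\zeta_1\wedge\dots\wedge d\zeta_j$ on $\cX$. The $\zeta_j$ are local coordinates at a general point of the center of $w$, so
\[
0=A_0(w)\leq A_1(w)\leq\dots\leq A_n(w)=A(w)\ .
\]
We define elements of $\Q^\Sigma$ by
\[
B_j:=A-A_j\ ,\qquad G_j:=B_j+bu\qquad(0\leq j\leq n)\ .
\]
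The $G_j$ are nonnegative and vanish at $v_\triv$, and $\int G_j\,d\fm\lesssim T$. For $\theta\in\R^{n+1}$ we write $\theta\cdot G=\sum_j\theta^jG_j$.

An \textbf{\emph{elementary function of degree}} $a$ is a function $f=\log|s|+\lambda-a\vp$ with $0\neq s\in H^0(X,aL)$ and $\lambda\in\R$. It has level $a$. For $F\in\R^\Sigma$ let $Q_a(F)$ be the supremum of the elementary functions of degree $a$ which are at most $F$ on $\Sigma$. The largest $\lambda$ allowed for $s$ defines a filtration of $H^0(X,aL)$, and $Q_a(F)$ is a maximum over a basis adapted to it.

The Jacobian $\Jac(s)=s_0^{n+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)$ of $n+1$ sections of $aL$ is a holomorphic section of $K_X+(n+1)aL$. For the corresponding elementary functions $f=(f_0,\dots,f_n)$ we put
\[
\jac(f):=\log|\Jac(s)|+\textstyle\sum_i\lambda_i-(n+1)a\vp+bu\ .
\]
If $\Jac(s)\neq0$, this function has level $(n+1)a+b$.

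\subsection{A lower bound for $Q_a$}
\begin{proposition}\label{extension}
Let $\chi$ be continuous of integer level $a'$, and let $f_0,\dots,f_n$ be elementary of degree $a$. Then on all of $X^{\mathrm{an}}$
\begin{align}
Q_{a'+(n+1)a+b}\big(\chi+(n+1)\max_if_i+G_0\big)&\geq\chi+\jac(f)\ ,\label{ext1}\\
Q_{a'+b}(\chi+G_0)&\geq\chi\ .\label{ext2}
\end{align}
\end{proposition}
\begin{proof}
By uniform approximation we may assume that $\chi^\sharp:=a'\vp+\chi$ equals $\frac1p\max_\beta(\log|\sigma_\beta|+c_\beta)$, for sections $\sigma_\beta$ generating $pa'L$. Subtracting constants, we may assume that $c_\beta,\lambda_i\leq0$. On $X\times\DD$, where $\DD$ is the unit disc, consider the psh weights
\[
\Xi=\tfrac1p\log\textstyle\sum_\beta|\tau|^{-2c_\beta}|\sigma_\beta|^2\ ,\qquad W=\Xi+(n+1)\log\sum_i|\tau|^{-2\lambda_i}|s_i|^2\ .
\]
Put $M=K_X+(a'+(n+1)a)L$. Fix $0<|\tau_0|<1/2$ and $x\in X$ with $\Jac(s)(x)\neq0$. A unitary change turns the sections $|\tau_0|^{-\lambda_i}s_i$ into sections $\tilde s_i$ with $\tilde s_1(x)=\dots=\tilde s_n(x)=0$. Apply Theorem \ref{ot} with $\ve=1/n$ to each function $y_i=\tilde s_i/\tilde s_0$ in turn, on an affine neighborhood of $x$, and multiply the result by $\tilde s_0^{n+1}$. Since $\prod_i(1+|y_i|^2)^{1+1/n}\leq(1+|y|^2)^{n+1}$, we obtain a section of $M$ on $X\times\{\tau_0\}$ which is $L^2$ for $W$. One more application extends it to a section $e$ on $X\times\DD$ with
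\[
|e(x,\tau_0)|=|\Jac(\tilde s)(x)|\ ,\qquad\int_{X\times\DD}|e|^2e^{-W}\leq Ce^{-\Xi(x,\tau_0)}\ .
\]
Here $C$ is independent of $(x,\tau_0)$.

As $W$ depends on $\tau$ only through $|\tau|$, every term of the Taylor series of $e$ in $\tau$ is $L^2$. Filter $H^0(X,M)$ by the least $q\geq 0$ such that $\tau^q$ times the section is $L^2$. Let $e_\alpha$ be an adapted basis of the subspace where $q$ is finite, with exponents $q_\alpha$. Then $e=\sum h_\alpha(\tau)\tau^{q_\alpha}e_\alpha$ with $h_\alpha$ holomorphic. By the maximum principle the $h_\alpha$ are bounded on $|\tau|\leq1/2$ by a multiple of the norm of $e$. Therefore
\[
|\tau|^{-2\sum\lambda_i}\,|\Jac(s)|^2\,e^{\Xi}\leq C\textstyle\sum_\alpha|\tau^{q_\alpha}e_\alpha|^2\qquad\mbox{for}\ |\tau|<1/2\ .
\]
Take orders of vanishing along invariant divisors over $X\times\{0\}$, and use the integrability of $\tau^{q_\alpha}e_\alpha$ along the same divisors. At every divisorial valuation we get
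\begin{multline*}
\chi^\sharp+\log|\Jac(s)|+\sum_i\lambda_i\ \leq\ \max_\alpha(\log|e_\alpha|-q_\alpha)\\
\leq\ \chi^\sharp+(n+1)\max_i(\log|s_i|+\lambda_i)+A+1\ .
\end{multline*}
The first inequality extends to $X^{\mathrm{an}}$ by density. For a positive integer $t$ we may apply this to the data $(tc_\beta,t\lambda_i)$, evaluate at $t$ times a valuation, and divide by $t$. This replaces the final $1$ by $1/t$. Multiply the $e_\alpha$ by sections generating $bL-K_X$ and let $t\to\infty$. This proves \eqref{ext1}.

The same argument applies with $b-n-1$ in place of $b$. Take $a=1$ and $\lambda_i=0$, so that $f_i\leq u$. The Jacobians of sections of $L$ have no common zero, so we obtain $Q_{a'+b}(\chi+G_0)\geq\chi+bu\geq\chi$.
\end{proof}

\subsection{Sections at contact points}
\begin{proposition}\label{peak}
Let $l\geq1$ be an integer, let $v\in S_l$, and put $a_1=l+b+2$.
\begin{enumerate}
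\item $\Pi_{a_1}(G_j)(v)=G_j(v)$ for $0\leq j\leq n$.
\item There are elementary functions $f_0,\dots,f_n$ of degree $3na_1+b+1$ and vectors $\theta_0,\dots,\theta_n\in[0,3n+1]^{n+1}$ such that
\[
f_i\leq\theta_i\cdot G\ \mbox{on}\ \Sigma\ ,\qquad\jac(f)(v)=G_0(v)+\textstyle\sum_i\theta_i\cdot G(v)\ .
\]
\end{enumerate}
\end{proposition}

Before the proof we fix some notation. Put $E=E_v$, and let $\cX^\circ$ be the complement in $\cX$ of the other components of $\cX_0$. For $F\in\Q^\Sigma$ put $D_F=\sum_w(F(w)-F(v))E_w$. Twisting by a multiple of $\cX_0$, we take $\cL=L+D_\vp$. A psh metric on $aL+D_F$ is the same thing as a psh metric on $aL$ over $\tau\neq0$ whose weight is at most
\begin{align}\label{growth}
(F(w)-F(v))\log|\tau|^{-2}+O(1)
\end{align}
near a general point of each $E_w$. We view it as a metric on $aL$ over $\cX^\circ$. An \emph{eigensection} is a section $\tau^qs$ with $s$ defined on $X$. Let $\Phi$ be the smooth semipositive metric on $\cL$ given by eigensections generating a multiple of $\cL$.

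Near a general point of $E_w$ the closed decomposable forms $\tau^{-A_j(w)}d\tau\wedge d\zeta_1\wedge\dots\wedge d\zeta_j$ do not vanish, so they define nested regular foliations. Hence there are coordinates $(\tau,\xi_1,\dots,\xi_n)$ on $\cX$ in which
\begin{align}\label{triangular}
\zeta_j=\zeta_j(\tau,\xi_1,\dots,\xi_j)\ ,\qquad\partial\zeta_j/\partial\xi_j=\tau^{A_j(w)-A_{j-1}(w)}\cdot\mbox{unit}\ .
\end{align}
We put $e_j=A_j(v)-A_{j-1}(v)$.

\begin{proof}[Proof of Proposition \ref{peak}]
\emph{Step 1. Metrics along linear sections.}
For some $p\geq2$ there is an eigensection $\sigma$ of $p((l+1)\cL+D_A)$ which vanishes on every $E_w$ with $w\neq v$, but not on $E$. To see this, choose a rational $\ve>0$ such that $\cL-2\ve\sum_{w\neq v}E_w$ is relatively ample. Since $v\in S_l$, uniform approximation of $l\vp+\Pi_l(A)$ gives an eigensection of a multiple of $l\cL+D_A+\ve\sum_{w\neq v}E_w$ which does not vanish on $E$. Multiply a power of it by such a section of the same multiple of the ample bundle.

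For $x\in X$ with $z_0(x)\neq0$ let $X_j(x)=\{z_i=\zeta_i(x)z_0\ ,\ 1\leq i\leq j\}$. Let $X^\circ$ be a dense Zariski open set on which $\zeta$ is \'etale and all these slices are smooth. Give $L'=(l+n+2)L$ the weight $\Lambda=(l+1)\Phi+(n+1)\Phi_0$, where $\Phi_0$ is a Fubini--Study metric on $L$. For $x\in X^\circ$ and $0<|\tau|<1$ define
\[
K_j(x,\tau):=\sup|g(x)|^{2/p}\ .
\]
The supremum is over the holomorphic sections $g\,(d\zeta_{j+1}\wedge\dots\wedge d\zeta_n)^p$ of $p(K_{X_j(x)}+L')$ with
\begin{align}\label{ball}
\int_{X_j(x)}|g|^{2/p}e^{-\Lambda(\cdot,\tau)}\,|d\zeta_{j+1}\wedge\dots\wedge d\zeta_n|^2\leq1\ .
\end{align}
These bundles are globally generated, so $K_j>0$. Let $\beta$ be a general section of $dL-K_X$ and set
\[
\kappa_j:=\log K_j+\log|\beta\Jac(z)|^2+B_j(v)\log|\tau|^2\ .
\]

Then $\kappa_j$ is a psh metric on $(l+b+1)L$ over $X\times\DD^*$. For $j=n$ this is clear, as $K_n=e^\Lambda$. For $j<n$ apply Theorem \ref{bpt} to the product with $\DD^*$ of the projection $[z_0:\dots:z_j]$, resolved by blowing up its base locus when $j\geq1$. Outside that locus, which has codimension at least two, the relative canonical bundle is $K_X+(j+1)L$. The frame $d\zeta_{j+1}\wedge\dots\wedge d\zeta_n$ corresponds to $\Jac(z)z_0^{j-n}$. Adding $\log|\beta z_0^{n-j}|^2$ gives the assertion.

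Consecutive metrics are related as follows. Fix $\tau$ and a slice $X_{j-1}(x)$. Choose a basis $(g_i)$ of its space of sections which has maximal determinant subject to \eqref{ball}. By Cramer's rule every $g$ satisfying \eqref{ball} has coefficients of modulus at most one, so $K_{j-1}\leq\sum|g_i|^{2/p}$. By taking residues, $g_i$ gives a holomorphic section on each smooth slice $\{\zeta_j=\mathrm{const}\}$. Let $h_i(\zeta_j)$ be its integral \eqref{ball} there. Then $|g_i|^{2/p}\leq h_i(\zeta_j)K_j$, and $\int_\C h_i\leq1$ by Fubini's theorem. Now let $\Gamma$ be a piece of a holomorphic curve in $X_{j-1}(x)\cap X^\circ$ on which $y=\tau^{-e_j}(\zeta_j-\mathrm{const})$ is at most $q$ to one. Since $B_{j-1}(v)-B_j(v)=e_j$, we conclude that
\begin{align}\label{fubini}
\int_\Gamma e^{\kappa_{j-1}-\kappa_j}\,|dy|^2\leq Cq\ ,
\end{align}
with $C$ independent of $\tau$, $x$ and $\Gamma$.

\smallskip
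\emph{Step 2. Restriction to $E$.}
Apply the submean inequality to $|g|^{2/p}$ in the variables $\xi_{j+1},\dots,\xi_n$ of \eqref{triangular}. It shows that $\kappa_j$ satisfies \eqref{growth} with $F=(l+1)\vp+B_j$. So $\kappa_j$ is a psh metric on
\[
\cN_j:=(l+b+1)\cL+D_{G_j}\ .
\]

We claim that $\kappa_j|_E\not\equiv-\infty$. The section $\tau^{-pA(v)}\sigma\Jac(z)^p$ of $p(K_{\cX/\C}+(l+1)\cL+(n+1)L)$ vanishes on every component except $E$. Its integrals \eqref{ball} therefore stay bounded as $\tau\to0$. Indeed, where $\tau=x_0\cdots x_r$ in local coordinates, $K_{\cX/\C}$ is generated by $dx_1\wedge\dots\wedge dx_n/(x_1\cdots x_r)$, and we may assume that none of $x_1,\dots,x_r$ defines $E$. Thus $\kappa_0$ is bounded below near a general point of $E$.

Next, apply \eqref{fubini} to small $\xi_j$-discs. By Jensen's inequality the mean of $\kappa_{j-1}$ over a fixed $\xi$-polydisc exceeds that of $\kappa_j$ by at most a constant, for $\tau\neq0$. Both means are subharmonic in $\tau$, so the same holds at $\tau=0$. The claim follows by induction on $j$.

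By Theorem \ref{gg}, for $q$ large and divisible, the eigensections generating the module of sections of $q(\cN_j+\cL)$ define a metric $\kappa_j'$ on $\cN_j+\cL=a_1\cL+D_{G_j}$ with
\begin{align}\label{algebraic}
\kappa_j+\Phi\leq\kappa_j'+O(1)\qquad\mbox{near}\ \cX_0\ .
\end{align}
In particular one of them does not vanish on $E$. This proves (1). We put $U:=\max_j\kappa_j'$, a psh metric on $a_1L$ over $\cX^\circ$.

\smallskip
\emph{Step 3. A flag in $E$.}
Choose a general point $x\in E$ at which all the $\kappa_j$ are finite, and center the coordinates \eqref{triangular} at $x$. Over a small disc, let $\cY_j$ be the closure in $\cX$ of the set $\{\tau\neq0\ ,\ z_i=\zeta_i(\tau,0)z_0\ \mbox{for}\ 1\leq i\leq j\}$. By \eqref{triangular} this analytic set equals $\{\xi_1=\dots=\xi_j=0\}$ near $x$. Let $Z_j$ be the component of $\cY_j\cap\cX_0$ through $x$. We obtain projective varieties
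\[
E=Z_0\supset Z_1\supset\dots\supset Z_n=\{x\}\ .
\]
The meromorphic function $y_j=\tau^{-e_j}(\zeta_j-\zeta_j(\tau,0))$ on $\cY_{j-1}$ is $\xi_j$ times a unit near $x$. So it restricts to a rational function on $Z_{j-1}$ which is a local equation for $Z_j$ at $x$.

\begin{claim}\label{pole}
On $Z_{j-1}$ we have $\kappa_{j-1}+\Phi+\log(1+|y_j|^2)\leq U+O(1)$.
\end{claim}
Take a resolution of $Z_{j-1}$ on which $y_j$ is a morphism to $\PP^1$ and $U$ has divisorial singularities. Write $\ell_D$ for the generic Lelong number along a prime divisor $D$ of the resolution; it may be negative over $E\setminus\cX^\circ$. By Siu's decomposition it suffices to show that $\ell_D$ of the left side is at least $\ell_D(U)$, for every $D$. In view of \eqref{algebraic}, it is enough to prove that
\begin{align}\label{lelong}
\ell_D(\kappa_{j-1})\geq\ell_D(\kappa_j)+q
\end{align}
when $y_j$ has a pole of order $q>0$ along $D$.

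Near a general point of $D$ choose coordinates $(\eta,\eta')$ with $y_j=\eta^{-q}$, where $\eta'$ consists of restrictions of rational functions on $\cX$. At the points of a small polydisc with $\eta\neq0$, the space $\cY_{j-1}$ is smooth with local coordinates $(\tau,y_j,\eta')$. We may also assume that these points lie in $\cX^\circ$ and outside the closure of $(X\setminus X^\circ)\times\C^*$. For fixed small $r$, the compact set $\{r\leq|\eta|\leq2r\ ,\ |\eta'|\leq\ve\}$ then lifts holomorphically to the nearby fibers of $\cY_{j-1}$, keeping $(y_j,\eta')$ constant. Apply \eqref{fubini} to the lifted $\eta$-annuli. By Jensen's inequality,
\[
\mathrm{mean}(\kappa_{j-1})\leq\mathrm{mean}(\kappa_j)+q\log r^2+C
\]
on the lifted set, with $C$ independent of $r$ and of $\tau\neq0$. The means are subharmonic in $\tau$, so this holds at $\tau=0$ too. Divide by $\log r^2<0$ and let $r\to0$. This proves \eqref{lelong}, and with it the claim.

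\smallskip
\emph{Step 4. Separation of jets.}
Choose an affine neighborhood $\Omega\subset E\cap\cX^\circ$ of $x$ such that $L$ is trivial on $\Omega$, each $\Omega_j=\Omega\cap Z_j$ is smooth, and $y_j$ is regular on $\Omega_{j-1}$ with zero scheme $\Omega_j$. Put
\[
W_j:=\Phi+3\sum_{i<j}(\kappa_i+\Phi)+3(n-j)U\ .
\]
These are psh weights on $a_2L$, where $a_2=3na_1+1$. We show by descending induction that the holomorphic top forms on $\Omega_j$ which are $L^2$ for $W_j$ generate the $1$-jets at $x$.

For $j=n$ this holds because $W_n(x)$ is finite. By Theorem \ref{ot}, such a form on $\Omega_j$ extends to a form $t$ on $\Omega_{j-1}$ which is $L^2$ for $W_j+2\log(1+|y_j|^2)$. By Claim \ref{pole}, $W_j+3\log(1+|y_j|^2)\leq W_{j-1}+O(1)$ on $\Omega_{j-1}$. So both $t$ and $y_jt$ are $L^2$ for $W_{j-1}$, which completes the induction.

Write $L^2(W)$ for the space of $a_2L$-valued holomorphic top forms on $\Omega$ that are $L^2$ for $W$. We have shown that $L^2(\Phi+3nU)$ generates the $1$-jets at $x$.

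\smallskip
\emph{Step 5. Removing the maximum.}
We claim that
\begin{align}\label{summation}
L^2(\Phi+3nU)=\sum_\theta L^2(\Phi+\theta\cdot\kappa')\ ,
\end{align}
where $\theta$ runs through the vectors in $\Q_{\geq0}^{n+1}$ with coordinate sum $3n$.

Let $E'\to E$ be a log resolution on which $\Phi$, the $\kappa'_j$ and all their partial maxima have divisorial singularities with normal crossing support. Let $W$ be a weight on $a_2L$ which is the sum of $\Phi$ and a nonnegative rational combination of these maxima. It determines a $\Q$-divisor $D_W$ of poles such that $a_2L+D_W$ is nef and big, and
\[
L^2(W)=H^0(E',K_{E'}+a_2L+\lceil D_W\rceil)\ .
\]
Suppose that $W$ contains a term $c\max(\kappa_j',\max_{i>j}\kappa'_i)$. For rational $t\in[0,1]$ let $W^t$ be obtained by replacing this term with $c(t\kappa_j'+(1-t)\max_{i>j}\kappa_i')$. Put $C_t=\lceil D_{W^t}\rceil$ and $C_{t',t''}=\max(C_{t'},C_{t''})$, so that $C_{0,1}=\lceil D_W\rceil$.

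Since the maximum is divisorial on $E'$, the components of $D_{W^t}$ whose coefficients increase with $t$ are disjoint from those whose coefficients decrease. For $t'<t<t''$ we therefore have an exact sequence
\[
0\to\cO(C_t)\to\cO(C_{t',t})\oplus\cO(C_{t,t''})\to\cO(C_{t',t''})\to0\ .
\]
After twisting by $K_{E'}+a_2L$ it is surjective on global sections, by the Kawamata--Viehweg theorem. The divisor $C_t$ jumps at finitely many rational $t$. Subdivide $[0,1]$ so that each interval contains at most one jump, located at an endpoint. On such an interval $C_{t',t''}$ equals $C_{t'}$ or $C_{t''}$. Hence $L^2(W)=\sum_tL^2(W^t)$. Applying this for $j=0,\dots,n-1$ proves \eqref{summation}.

\smallskip
\emph{Step 6. Extension to $\cX$.}
Apply the last part of Theorem \ref{ot} with $y=\tau$, on the part $|\tau|<1/2$ of an affine open subset of $\cX^\circ$ containing $x$. Each element of $L^2(\Phi+\theta\cdot\kappa')$ extends to a section of $K_\cX+a_2L$ which is square integrable against
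\[
e^{-\Phi-\theta\cdot\kappa'}\,|\tau|^{-2}(\log|\tau|)^{-2}\ .
\]
Being $L^2$, the extension is holomorphic on $\cX^\circ\cap\{|\tau|<1/2\}$. The weight is invariant under rotation of $\tau$, so the extension is an orthogonal sum of square integrable eigensections.

By Steps 4 and 5 we can therefore choose $n+1$ such eigensections $\tau^{q_i}s_i\,d\tau$ whose Jacobian along the fibers of $\tau$ does not vanish at $x$. Here $s_i\in H^0(X,K_X+a_2L)$, and the $i$-th section belongs to some vector $\theta_i'$. Put $F_i=a_2\vp+\theta_i'\cdot G$. Integrability along $E_w$ together with \eqref{growth}, and the nonvanishing at $x$, give
\begin{align*}
q_i+w(s_i)+A(w)&\geq F_i(v)-F_i(w)\qquad(w\in\Sigma)\ ,\\
\textstyle\sum_iq_i+v(\Jac(s))+(n+2)A(v)&=0\ .
\end{align*}
Let $\beta'$ be a general section of $bL-K_X$, and set
\[
f_i=\log|\beta's_i|+F_i(v)-q_i-(a_2+b)\vp\ ,\qquad\theta_i=\theta_i'+(1,0,\dots,0)\ .
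\]
Since $G_0=A+bu$, the two relations above are the two assertions of (2).
\end{proof}

\subsection{Admissible functions}
Put $\Theta:=(n+1)(3n+1)$ and $\widehat G:=G_0+\Theta\sum_jG_j$.
\begin{definition}
A function $r$ of integer level $l$ is \textbf{\emph{$l$-admissible}} if, for every $c\in\R^{n+1}$ and every continuous $\chi$ of integer level $a$,
\begin{align}\label{admissible}
Q_{a+l}\Big(\chi+G_0+2\Theta\sum_j(G_j-c_j)_+\Big)\geq\chi+r-\Theta\sum_jc_j\ .
\end{align}
\end{definition}

\begin{corollary}\label{sequence}
There are a power of two $C_0=C_0(n,d)\geq2b$ and functions $r_l$ which satisfy the hypotheses of Lemma \ref{scales} with $F=\widehat G$, and such that $r_l$ is $l$-admissible for $l\geq C_0$.
\end{corollary}
\begin{proof}
Admissibility is preserved by finite maxima and by increasing $l$. The function $0$ is $b$-admissible by \eqref{ext2}. Taking $\chi=0$ and $c=G(w)$ shows that admissible functions are at most $\widehat G$ on $\Sigma$.

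Given $v\in S_l$, take $f_i$ and $\theta_i$ from Proposition \ref{peak}. Put $\theta=\sum_i\theta_i\in[0,\Theta]^{n+1}$ and
\[
r_{v,l}:=\jac(f)+\sum_j(\Theta-\theta^j)\,\Pi_{a_1}(G_j)\ .
\]
Then $r_{v,l}(v)=\widehat G(v)$. Apply \eqref{ext1} to the elementary functions $f_i-\theta_i\cdot c$ and to $\chi+\sum_j(\Theta-\theta^j)(\Pi_{a_1}(G_j)-c_j)$. On $\Sigma$, both this last sum and $(n+1)\max_i(f_i-\theta_i\cdot c)$ are at most $\Theta\sum_j(G_j-c_j)_+$. All the degrees and levels added to that of $\chi$ are $\lesssim l$. So $r_{v,l}$ is $C_0l$-admissible for a suitable $C_0$.

Set $r_l=0$ for $l<C_0$. For $l\geq C_0$ let $r_l$ be the maximum of $r_{l/2}$ and the functions $r_{v,l/C_0}$ with $v\in S_{l/C_0}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Coercive Estimate}
We now define the degeneration of $X_k$ that will replace $\vp$. Put
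\[
F:=G_0+2\Theta\sum_jG_j\ ,\qquad\psi:=\vp+\tfrac1kQ_k(F)\ ,\qquad\ve_k:=T\,\frac{(\log k)^2}{k^2}\ .
\]
Since $F$ and $\vp$ are rational on $\Sigma$, the function $\psi$ has the form required in \eqref{slope}.

\subsection{The energy}
\begin{proposition}\label{energy}
We have $\vp\leq\psi\leq0$, $\int(\psi-\vp)\,d\fm\lesssim T/k$, and $\sI(\vp,\psi)\lesssim\ve_k$.
\end{proposition}
\begin{proof}
Let $l$ be the largest power of two with $(2\Theta(n+1)+1)l\leq k$. Then $k\lesssim l$, and $l\geq C_0$ as $k$ is large. Let $r_l$ be as in Corollary \ref{sequence}, and put $g_j=\Pi_l(G_j)$. By Proposition \ref{peak}(1), Lemma \ref{scales} also applies to the sequence of envelopes of $G_j$, with the terms of level less than $C_0$ replaced by $0$. Hence
\begin{align}\label{close}
\sI(\vp,\vp+r_l/l)\lesssim\ve_k\ ,\qquad\sI(\vp,\vp+g_j/l)\lesssim\ve_k\ .
\end{align}

Define
\[
h_j:=\sup_{c\in\R}\Big(\Pi_l\big(\min(G_j-c,0)\big)+c/2\Big)\ .
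\]
Only $0\leq c\leq\max G_j$ matters, and the dependence on $c$ is Lipschitz. So $h_j$ is continuous of level $l$. Moreover $0\leq h_j\leq g_j/2$. We claim that
\begin{align}\label{midpoint}
\sE(\vp+h_j/l)\geq\tfrac12\big(\sE(\vp)+\sE(\vp+g_j/l)\big)\ .
\end{align}
For $s\in H^0(X,plL)$ let $\lambda^0(s)$, $\lambda^1(s)$ and $\lambda(s)$ be its weights with respect to $\vp$, $\vp+g_j/l$ and $\vp+h_j/l$, as in \eqref{volume}. The choice $c=(\lambda^1(s)-\lambda^0(s))/p$ shows that $\lambda(s)\geq(\lambda^0(s)+\lambda^1(s))/2$. Sum this over a basis adapted to both $\lambda^0$ and $\lambda^1$, and let $p\to\infty$. Then \eqref{volume} gives \eqref{midpoint}.

Now apply \eqref{admissible} to $r_l$ and $\chi=2\Theta\sum_j\Pi_l(\min(G_j-c_j,0))$, which has level $k-l$. The argument of $Q_k$ is at most $F-2\Theta\sum_jc_j$ on $\Sigma$. Taking the supremum over $c$ we obtain
\[
\psi\ \geq\ \psi^-:=\vp+\tfrac1k\Big(r_l+2\Theta\sum_jh_j\Big)\ \geq\ \vp\ .
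\]
Also $\psi\leq\vp+F/k$ on $\Sigma$. As $F(v_\triv)=0$ and $\int F\,d\fm\lesssim T$, the first two assertions follow.

Put $\vp'=\vp_{l/C_0}$ and $\fm'=\fm_{l/C_0}$. By Lemma \ref{flow}, $\sI(\vp,\vp')\lesssim\ve_k$. From \eqref{midpoint}, \eqref{close} and \eqref{quasi},
\[
\sD(\vp',\vp+h_j/l)+\frac1l\int(g_j/2-h_j)\,d\fm'\leq\frac{\sD(\vp',\vp)+\sD(\vp',\vp+g_j/l)}2\lesssim\ve_k\ .
\]
Both terms on the left are nonnegative. Since $\psi^-$ is a convex combination of $\vp$, $\vp+r_l/l$ and the $\vp+h_j/l$, we get $\sD(\vp',\psi^-)\lesssim\ve_k$. On the support of $\fm'$ we have $r_l=\widehat G$ and $g_j=G_j$, and therefore
\[
k(\psi-\psi^-)\leq2\Theta\sum_j(g_j/2-h_j)\ .
\]
Hence $\int(\psi-\psi^-)\,d\fm'\lesssim\ve_k$. By \eqref{sandwich}, $\sD(\vp',\psi)\lesssim\ve_k$, and \eqref{quasi} completes the proof.
\end{proof}

\subsection{The entropy}
\begin{proposition}\label{entropy}
$\sH(\psi)-\sH(\vp)\lesssim k\ve_k$.
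\end{proposition}
\begin{proof}
Put $N=(n+1)k$. Write $Q_k(F)=\max_\alpha f_\alpha$ using an adapted basis $(s_\alpha)$ with weights $\lambda_\alpha$. Let $\rho$ be the maximum of $\jac$ over all $(n+1)$-tuples of the $f_\alpha$. It has level $N+b$. We claim that
\begin{align}\label{jacobian}
\rho\leq N(\psi-\vp)+A+bu
\end{align}
on $\Sigma$, and that equality holds on the support of $\MA(\psi)$.

For $w\in\Sigma$ the sections $\tau^{-w(s_\alpha)}s_\alpha$ are holomorphic at a general point of $E_w$. So are their Jacobians along the fibers of $\tau$, which gives \eqref{jacobian}. For the equality we may make a base change. Then $\psi$ comes from a normal test configuration with reduced central fiber, on which the $\tau^{-\lambda_\alpha}s_\alpha$ define a finite map to $\PP^{N_k}\times\C$. The measure $\MA(\psi)$ is carried by the components of this central fiber. On each of them the map is generically an immersion, so one of the Jacobians does not vanish there. This is the asserted equality.

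Consider the continuous psh functions
\[
\chi^-:=\frac{N(\psi+\vp_N)}{2N+b}\ ,\qquad\chi:=\max\Big(\chi^-,\ \vp+\frac{\rho}{2N+b}\Big)\ .
\]
Proposition \ref{energy}, Lemma \ref{flow} and convexity of $\sD$ give $\sI(\vp,(\psi+\vp_N)/2)\lesssim\ve_k$. Apply \eqref{quadratic} to the segment from $(\psi+\vp_N)/2$ to $0$. It follows that $\sI(\vp,\chi^-)\lesssim\ve_k$. By \eqref{jacobian}, $\chi=\chi^-$ on $S_N$. So \eqref{sandwich} gives $\sD(\vp_N,\chi)\leq\sD(\vp_N,\chi^-)$, and hence $\sI(\vp,\chi)\lesssim\ve_k$.

The function
\begin{align*}
f&:=(2N+b)(\chi-\vp)-N(\psi-\vp)-bu\\
&\phantom{:}=\max\big(\Pi_N(A),\ \rho-N(\psi-\vp)-bu\big)
\end{align*}
is at most $A$ on $\Sigma$ and at least $A$ on the support of $\MA(\psi)$. Therefore
\[
\sH(\psi)-\sH(\vp)\leq\int f\,(\MA(\psi)-\MA(\vp))\ .
\]
Apply \eqref{bilinear} with $t=1$ to $\chi-\vp$ and $\psi-\vp$, and with $t=1/k$ to $u=0-\vp$. The right side is then $\lesssim k\ve_k+T/k\lesssim k\ve_k$.
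\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first two inequalities in \eqref{rate} follow from the definitions. By \eqref{almost}, Lemma \ref{lipschitz} and Propositions \ref{energy} and \ref{entropy},
\[
\sM(\psi)-\gamma\sJ(\psi)\lesssim T/k+k\ve_k+\sqrt{T\ve_k}\lesssim T(\log k)^2/k\ .
\]
Moreover $\sJ(\psi)\geq T-\int(\psi-\vp)\,d\fm\geq T/2$, since $k$ is large. Now \eqref{slope} gives the third inequality. The last assertion follows from Proposition \ref{exponent}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
Properness means that $\gamma>0$. In that case Proposition \ref{exponent} gives $m_k=c_k/\gamma_k+O(1)$, and (1) follows from \eqref{rate}. If $\gamma\leq0$ and $m_k<\infty$, then $k/(2m_k)\leq c_k/(m_k+1)\leq\gamma_k\leq C(\log k)^2/k$.
\end{proof}

\subsection{Optimality}
\begin{proof}[Proof of Theorem \ref{sharp}]
On a curve Aubin's functionals satisfy $I_\om=2J_\om$, and
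\[
\nu_\om(\phi)=\frac1d\int_X\log\Big(\frac{\om_\phi}{\om}\Big)\om_\phi+\frac{2g-2}{d}J_\om(\phi)+O(1)\ .
\]
The deformation to the normal cone of a point, with rational parameter $0<c<d$, has $\sH=c/d$ and $\sJ=c^2/(2d)$. Letting $c\to d$ gives $\gamma\leq2g/d$.

The bundles $L$ such that $kL\cong\cO(kd\cdot x)$ for some $k$ and some $x\in X$ form a countable union of curves in $\mathrm{Pic}^d(X)$, which has dimension $g\geq2$. For any other $L$, nonzero sections of $kL$ vanish to order at most $kd-1$ at every point. Let $0<t<k/(kd-1)$. By Weierstrass preparation and compactness, $\int_X|s|_{h^k}^{-2t/k}\om$ is bounded as $s$ ranges over the unit sphere of $H^0(X,kL)$. Every $\phi\in\cB_k$ satisfies $\phi-\sup\phi\geq\frac1k\log|s|_{h^k}^2-O(1)$ for some such $s$. So $\int_Xe^{-t(\phi-\sup\phi)}\om$ is bounded on $\cB_k$.

By Jensen's inequality the entropy term is then at least $tI_\om-O(1)$ on $\cB_k$. Thus
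\[
\gamma_k\geq\frac{2g-2}{d}+\frac{2k}{kd-1}\geq\frac{2g}{d}+\frac{2}{d^2k}\ .
\]
Letting $k\to\infty$ in \eqref{rate} shows that $\gamma=2g/d$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix I: Non-Archimedean Background}\label{app1}
The material here is taken from \cite{bj1} and \cite{bj2}. Let $X^{\mathrm{an}}$ be the Berkovich space of $X$ over the trivially valued field $\C$. The divisorial valuations are dense in it, and $A$ denotes the log discrepancy. A section $s$ of a line bundle defines the function $\log|s|(v)=-v(s)$. The $aL$-psh functions are the decreasing limits of functions $\frac ap\max_\alpha(\log|s_\alpha|+\lambda_\alpha)$, where the $s_\alpha$ generate $pL$. The continuous ones are the uniform limits. We say ``psh'' when $a=1$. A psh function attains its supremum at $v_\triv$. An ample test configuration determines a continuous psh function, its potential.

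Intersection numbers on compactified test configurations extend to a symmetric multilinear \emph{energy pairing} $(L_0,\chi_0)\cdots(L_n,\chi_n)$, which vanishes when all $\chi_i=0$. It is increasing in $\chi_0$ when the other factors are psh. If $\Gamma$ is a product of $n-1$ psh factors, the quadratic form $-(0,g)^2\cdot\Gamma$ is nonnegative. For continuous psh $\chi,\chi'$ one sets $\int g\MA(\chi)=d^{-1}(0,g)\cdot(L,\chi)^n$ and
\begin{gather*}
\sE(\chi)=\frac{(L,\chi)^{n+1}}{(n+1)d}\ ,\quad\sR(\chi)=\frac{(K_X,0)\cdot(L,\chi)^n}{d}\ ,\quad\sH(\chi)=\int A\MA(\chi)\ ,\\
\sM=\sH+\sR+\mu\sE\ ,\qquad\sJ(\chi)=\sup\chi-\sE(\chi)\ ,\\
\sI(\chi,\chi')=\int(\chi'-\chi)(\MA(\chi)-\MA(\chi'))\ ,\\
\sD(\chi,\chi')=\sE(\chi)-\sE(\chi')+\int(\chi'-\chi)\MA(\chi)\ .
\end{gather*}
The functional $\sE$ is increasing and concave. So $\sD$ is convex in its second argument, and
\begin{align}\label{sandwich}
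\sD(\chi,\chi_2)\leq\sD(\chi,\chi_1)+\int(\chi_2-\chi_1)\MA(\chi)\qquad\mbox{if}\ \chi_1\leq\chi_2\ .
\end{align}
We use the following estimates \cite[\S\S3, 7]{bj1}:
\begin{gather}
\tfrac1{n+1}\sI\leq\sD\leq\sI\ ,\qquad\sI(\chi,\chi'')\lesssim\sI(\chi,\chi')+\sI(\chi',\chi'')\ ,\label{quasi}\\
\sI(\chi,\chi+t(\chi'-\chi))\lesssim t^2\,\sI(\chi,\chi')\qquad(0\leq t\leq1)\ .\label{quadratic}
\end{gather}
They imply that for $0<t\leq1$
\begin{align}\label{bilinear}
\Big|\int(\chi'-\chi)(\MA(\chi'')-\MA(\chi))\Big|\lesssim t\,\sI(\chi,\chi')+t^{-1}\,\sI(\chi,\chi'')\ .
\end{align}
Indeed, the integral equals $\sD(\chi'',\chi')-\sD(\chi'',\chi)-\sD(\chi,\chi')$, which settles the case $t=1$. In general, replace $\chi'$ by $\chi+t(\chi'-\chi)$.

\emph{Envelopes} \cite[\S\S4, 5, 8]{bj1}. Let $\Sigma$ be the set of valuations given by the central fiber of a smooth test configuration dominating $X\times\C$, and let $F\in\R^\Sigma$. Since $X$ is smooth, there is a largest psh function which is at most $F$ on $\Sigma$, and it is continuous. Its Monge--Amp\`ere measure is supported on the points of $\Sigma$ where it equals $F$. If $F$ is the restriction of the potential of a relatively ample bundle on this test configuration, the envelope is that potential.

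\emph{Volumes} \cite{be}, \cite{bj2}. Let $\chi$ be continuous and psh. The \emph{weight} $\lambda(s)$ of $s\in H^0(X,pL)$ with respect to $\chi$ is the largest $\lambda$ with $\log|s|+\lambda\leq p\chi$. Then
\begin{align}\label{volume}
\sE(\chi)=\lim_{p\to\infty}\frac{1}{p\,h^0(X,pL)}\ \max_{(s_\alpha)}\sum_\alpha\lambda(s_\alpha)\ .
\end{align}
The maximum is over all bases, and is attained by any basis adapted to the filtration by weights.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix II: Extension and Positivity}\label{app2}
\begin{theorem}[Ohsawa--Takegoshi, see \cite{dem1}]\label{ot}
Let $\Omega$ be a Stein manifold, $W$ a psh function on it, and $y$ a holomorphic function with $dy\neq0$ along $Z=\{y=0\}$. Let $\ve>0$. For every holomorphic top form $t$ on $Z$ which is $L^2$ for $W$, there is a holomorphic top form $\tilde t$ on $\Omega$, equal to $dy\wedge t$ along $Z$, with
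\[
\int_\Omega\frac{|\tilde t|^2e^{-W}}{(1+|y|^2)^{1+\ve}}\leq C_\ve\int_Z|t|^2e^{-W}\ .
\]
If $|y|<1/2$, the same holds with denominator $|y|^2(\log|y|)^2$.
\end{theorem}

\begin{theorem}[{\cite{bp}, \cite[\S4.2]{pt}}]\label{bpt}
Let $Y\to Z$ be a projective surjective map of complex manifolds with connected fibers. Let $L'$ be a line bundle on $Y$ with a smooth semipositive weight $\Lambda$, and suppose that $p(K_{Y/Z}+L')$ has nonzero sections on the smooth fibers $Y_z$. On each of them consider the weight $\log\sup|g|^{2/p}$, the supremum being over the sections with $\int_{Y_z}|g|^{2/p}e^{-\Lambda}\leq1$. These weights form a psh metric on $K_{Y/Z}+L'$, which extends to a psh metric over all of $Y$.
\end{theorem}

\begin{theorem}[Nadel, Siu, Demailly, see \cite{dem2}]\label{gg}
Let $\cX$ be a manifold, projective over a disc, and $\cL$ a relatively ample $\Q$-line bundle. Let $\kappa$ be a psh metric on a $\Q$-line bundle $\cN$. For $q$ large and divisible the sheaf $\cO(q\cN+q\cL)\otimes\mathcal J(q\kappa)$ is globally generated, where $\mathcal J$ denotes the multiplier ideal. Local generators $f_i$ of $\mathcal J(q\kappa)$ satisfy $q\kappa\leq\log\sum|f_i|^2+O(1)$.
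\end{theorem}

\begin{thebibliography}{BHJ19}
\bibitem[BM93]{bm} D. Bayer and D. Mumford, \emph{What can be computed in algebraic geometry?}, in Computational algebraic geometry and commutative algebra, Cambridge Univ. Press, 1993.
\bibitem[BP08]{bp} B. Berndtsson and M. P\u{a}un, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. 145 (2008).
\bibitem[BE21]{be} S. Boucksom and D. Eriksson, \emph{Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. 378 (2021).
\bibitem[BHJ19]{bhj} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. 21 (2019).
\bibitem[BJ21]{bj2} S. Boucksom and M. Jonsson, \emph{A non-Archimedean approach to K-stability, I}, arXiv:2107.11221.
\bibitem[BJ22]{bj1} S. Boucksom and M. Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse Math. 31 (2022).
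\bibitem[BJ25]{bj3} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.
\bibitem[CC21]{cc} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II)}, J. Amer. Math. Soc. 34 (2021).
\bibitem[DZ25]{dz} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint, 2025.
\bibitem[Dem00]{dem1} J.-P. Demailly, \emph{On the Ohsawa--Takegoshi--Manivel $L^2$ extension theorem}, in Complex analysis and geometry, Progr. Math. 188, Birkh\"auser, 2000.
\bibitem[Dem12]{dem2} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.
\bibitem[DR24]{dr} R. Dervan and R. Reboulet, \emph{Arcs, stability of pairs and the Mabuchi functional}, arXiv:2409.13617.
\bibitem[JRT24]{jrt} C. Jin, Y. A. Rubinstein and G. Tian, \emph{Asymptotics of discrete Okounkov bodies and thresholds}, arXiv:2410.20694.
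\bibitem[JM08]{jm} S.-Y. Jow and E. Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. 15 (2008).
\bibitem[Li22]{li} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem[LX14]{lx} C. Li and C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. 180 (2014).
\bibitem[Mus02]{mus} M. Musta\c{t}\u{a}, \emph{The multiplier ideals of a sum of ideals}, Trans. Amer. Math. Soc. 354 (2002).
\bibitem[Pau12]{paul12} S. T. Paul, \emph{Hyperdiscriminant polytopes, Chow polytopes, and Mabuchi energy asymptotics}, Ann. of Math. 175 (2012).
\bibitem[Pau13]{paul13} S. T. Paul, \emph{Stable pairs and coercive estimates for the Mabuchi functional}, arXiv:1308.4377.
\bibitem[Pau21]{paul21} S. T. Paul, \emph{Mahler measures, stable pairs, and the global coercive estimate for the Mabuchi functional}, arXiv:2105.01240.
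\bibitem[PSZ23]{psz} S. T. Paul, S. Sun and J. Zhang, \emph{On the generalized numerical criterion}, arXiv:2310.17608.
\bibitem[PT18]{pt} M. P\u{a}un and S. Takayama, \emph{Positivity of twisted relative pluricanonical bundles and their direct images}, J. Algebraic Geom. 27 (2018).
\bibitem[Pen25]{peng} J. Peng, \emph{Asymptotics of stability thresholds}, arXiv:2509.16458.
\bibitem[Tru26]{tru} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S. Boucksom, arXiv:2605.30063.
\end{thebibliography}
\end{document}
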